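# Instance optimality of adaptive finite elements, and optimal rates for elastic contact with Nitsche's method

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an adaptive Nitsche method for frictionless contact of two elastic bodies converges at the rate of best *unconstrained* finite element approximation. The result holds for non-matching meshes and every polynomial degree, with no assumption on the regularity of the solution or on the contact set. It covers all rates $N^{-s}$ in two dimensions, and all $s<1$ in three. The proof charges the marked elements to the bisections of one fixed competitor. The same principle shows that the standard adaptive method with Dörfler marking for the Poisson problem is *instance optimal*, in every dimension and for every polynomial degree.

## 1. Introduction

Gustafsson, Stenberg and Videman [13] analysed Nitsche's method for two-body contact. Their computations indicate that adaptivity restores the optimal convergence rate despite the contact singularities. This raises the question of whether adaptive meshes are provably as good as the best meshes.

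An adaptive method is *rate optimal* if it attains the algebraic rates that optimally chosen meshes attain. It is *instance optimal* if each of its meshes is, up to a constant, as accurate as every mesh using a fixed fraction of its refinements. The second property is stronger.

**Known results for linear problems.** Rate optimality of Dörfler marking with a small bulk parameter $\theta$ is due to Stevenson [18] and Cascón, Kreuzer, Nochetto and Siebert [6]; see also [4]. Diening and Storn [11] recently extended it to every $\theta<1$ for the Poisson problem, and Li [17] proved rate optimality of maximum marking. Instance optimality is known in two dimensions, with an added coarsening step [3] or with the modified maximum marking of Diening, Kreuzer and Stevenson [10, 14, 16]. To my knowledge it was not known for Dörfler marking, nor for any method without coarsening in dimension $d\ge3$.

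**Known results for contact.** Optimal a priori estimates hold for solutions in $H^\tau$ with $\tau>3/2$ [8, 9, 12]. Krause, Veeser and Walloth [15] gave a reliable and efficient estimator for the Signorini problem with linear elements. For Nitsche's method, the estimator of [7] needs a saturation assumption. The estimator of [13] avoids it, but contains a complementarity term with no efficiency bound. The closest result on optimal adaptive rates that I know is that of Carstensen and Hu [5], for the scalar obstacle problem with an affine obstacle and linear elements. I know of none for contact.

**New results.**

- **Theorem A (§2).** The standard adaptive method for the Poisson problem is instance optimal for all $d\ge2$, all degrees $p\ge1$ and all $\theta\in(0,1)$.
- **Theorem B (§3).** For the Nitsche methods of [13], a residual estimator without a complementarity term is reliable. An adaptive loop driven by it is rate optimal for all $s>0$ if $d=2$, and for all $s<1$ if $d=3$.

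For $d=3$ this includes the full rate $p/3$ of linear and quadratic elements. The range $s\ge1$ in three dimensions remains open. Theorem B uses Dörfler's criterion with a modified ordering of the elements. Both theorems assume exact discrete solutions, and they bound mesh sizes rather than computing time.

## 2. Counting marked elements

### 2.1 Meshes

Let $T_0$ be a conforming simplicial mesh. A *node* is a closed simplex $K$ obtained from an element of $T_0$ by $\operatorname{lev}K\ge0$ newest-vertex bisections. Nodes are uniformly shape regular. A *mesh* is a conforming partition into nodes.

Let $I(T)$ be the set of nodes that are bisected in producing $T$, and put
$$|T|=\#I(T)=\#T-\#T_0 .$$
Write $T\le T'$ if $I(T)\subset I(T')$. The partitions $T\vee T'$ and $T\wedge T'$ correspond to the union and the intersection of $I(T)$ and $I(T')$. The overlay $T\vee T'$ is a mesh [6, 18].

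Every element of $T\wedge T'$ belongs to $T$ or to $T'$, and $T\wedge T'$ is also a mesh. Indeed, let $K\in T$ and $K'\in T'$ be two of its elements. Since $K'$ is a union of elements of $T$, the set $K\cap K'$ is a convex union of faces of $K$, hence a face of $K$. By symmetry it is a face of $K'$.

An adaptive loop computes indicators $\eta_k(K)=\eta_{T_k}(K)$, marks a set $M_k\subset T_k$, and refines it to obtain $T_{k+1}$. We write $\eta_T(S)^2=\sum_{K\in S}\eta_T(K)^2$ and $\eta_T=\eta_T(T)$. Dörfler's criterion is
$$\eta_k(M_k)^2\ge\theta\,\eta_k^2. \tag{1}$$
For the smallest conforming refinement that bisects $M_k$, the closure estimate [3, 19] states
$$|T_\ell|\le C_{\rm cl}\sum_{k<\ell}\#M_k. \tag{2}$$

We write $\|\cdot\|_\omega$ for the $L^2(\omega)$ norm. With $h_K=\operatorname{vol}(K)^{1/d}$, the oscillation of a load $f$ on a set $S$ of elements is
$$\operatorname{osc}(S)^2=\sum_{K\in S}h_K^2\min_{P\in\mathbb P_{p-1}}\|f-P\|_K^2 .$$
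It does not increase under refinement.

### 2.2 The standard method is instance optimal

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz polytope, $f\in L^2(\Omega)$, and let $u\in H^1_0(\Omega)$ solve $-\Delta u=f$. Initialise the bisection as in [11]: by matching refinement edges if $d=2$, or by colouring in any dimension. The overlay property and (2) hold in both cases.

Let $u_T$ be the Galerkin solution with continuous elements of degree $p$. The indicators and the total error are
$$\eta_T(K)^2=h_K^2\|f+\Delta u_T\|_K^2+h_K\|[\![\partial_nu_T]\!]\|^2_{\partial K\cap\Omega},$$
$$E(T)^2=\|\nabla(u-u_T)\|_\Omega^2+\operatorname{osc}(T)^2 .$$

**Theorem A.** *Let $0<\theta<1$, and let each $M_k$ have minimal cardinality, up to a fixed factor, among the sets satisfying (1). There is a constant $C$, depending only on $T_0$, $p$, $\theta$ and that factor, such that*
$$E(T_\ell)\le C\,E(T^*)$$
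*for every $\ell$ and every mesh $T^*$ with $C|T^*|\le|T_\ell|$.*

*Proof.* It is classical that $\eta_T\simeq E(T)$ [21]. We use four facts.

1. If $T\le T'$, then $\eta_{T'}\le C_1\eta_T$. This holds because $E$ is monotone.

2. For any two meshes, $\eta_{T\wedge T'}\le C_2(\eta_T+\eta_{T'})$. Indeed, Veeser's theorem [20] gives
$$\|\nabla(u-u_T)\|_\Omega^2\simeq\sum_{K\in T}\min_{P\in\mathbb P_p}\|\nabla(u-P)\|_K^2 .$$
So $\eta_T^2$ is equivalent to a sum over $K\in T$ of nonnegative terms that depend only on $K$. Now use $T\wedge T'\subset T\cup T'$.

3. There is $\rho<1$ with $\eta_{k+m}\le C_3\rho^m\eta_k$ for all $k,m\ge0$. This is linear convergence [4, 6].

4. There are $\kappa>0$ and $C_4$ such that $T'\ge T_k$ and $\eta_{T'}\le\kappa\eta_k$ imply $\#M_k\le C_4(|T'|-|T_k|)$. This follows from minimality of $M_k$ and the existence of a set of that size satisfying (1). For small $\theta$, such a set is given by [4, Proposition 4.12]. For every $\theta<1$, it is given by the extended comparison lemma of [11].

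Fix $m\ge1$ with $C_1C_2C_3\rho^m\le\kappa/2$. Suppose that
$$\eta_\ell>2C_1^2C_2\kappa^{-1}\eta_{T^*}. \tag{3}$$
By fact 1, $C_1C_2\eta_{T^*}\le\kappa\eta_k/2$ for every $k\le\ell$. For such $k$, consider
$$T_k'=T_k\vee(T_{k+m}\wedge T^*).$$
This mesh adds to $T_k$ only those bisections of $T^*$ that the algorithm itself performs in its next $m$ steps. Facts 1–3 give
$$\eta_{T_k'}\le C_1C_2(\eta_{k+m}+\eta_{T^*})\le\kappa\eta_k .$$
By fact 4,
$$\#M_k\le C_4\,\#\bigl(I(T^*)\cap(I(T_{k+m})\setminus I(T_k))\bigr).$$
A node belongs to $I(T_{k+m})\setminus I(T_k)$ for at most $m$ values of $k$. Summing and using (2) yields $|T_\ell|\le C_{\rm cl}C_4m|T^*|$.

Hence (3) fails whenever $|T_\ell|>C_{\rm cl}C_4m|T^*|$. The case $T^*=T_0$ is covered by fact 1. ∎

**Remark.** For small $\theta$, the proof gives instance optimality with respect to the estimator for every conforming Lagrange method in $H^1_0$ that satisfies the axioms of [4], reliability and Céa's lemma. Only fact 2 needs checking. Stability of the estimator on common elements gives
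$$\eta_{T\wedge T'}\lesssim\eta_T+\eta_{T'}+\|u_{T\wedge T'}-u_T\|_{H^1}+\|u_{T\wedge T'}-u_{T'}\|_{H^1}.$$
Céa's lemma, [20] and reliability bound the last two terms by a multiple of $\eta_T+\eta_{T'}$.

### 2.3 Marking with prices

For contact we have neither monotonicity nor linear convergence. The following rule makes both unnecessary. Fix $0\le\theta<1$.

> Every node has a price, initially $1$. At step $k$, stop if $\eta_k=0$. Otherwise let $c_k(K)>0$ be the current prices and put
> $$M(t)=\{K\in T_k:\ t\,\eta_k(K)^2\ge c_k(K)\}.$$
> Let $t_k$ be the smallest $t$ for which $M(t)$ is nonempty and satisfies (1). Mark $M_k=M(t_k)$. Lower the price of each $K\in T_k$ by the payment $a_k(K)=\min\{c_k(K),\,t_k\eta_k(K)^2\}$.

This is Dörfler marking with the elements sorted by $\eta_k(K)^2/c_k(K)$. Unmarked elements keep a positive price. The update is modelled on primal–dual covering algorithms [1]. For $\theta=0$, mesh-independent indicators and no closure, it reduces to Binev's tree algorithm [2].

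**Lemma 1.** *Let $S$ be a finite set of nodes and let $\theta'>\theta$. If $\eta_k(T_k\cap S)^2\ge\theta'\eta_k^2>0$ for all $k<\ell$, then*
$$\sum_{k<\ell}\#M_k\le\frac{\#S}{\theta'-\theta}.$$

*Proof.* Over its lifetime a node pays at most $1$, and a marked node pays exactly $1$. Hence $\sum_{k<\ell}\#M_k\le\sum_{k<\ell}t_k\eta_k^2$.

The set $M^\circ=\{K\in T_k:t_k\eta_k(K)^2>c_k(K)\}$ equals $M(t)$ for some $t<t_k$. Therefore $\eta_k(M^\circ)^2\le\theta\eta_k^2$. Every element outside $M^\circ$ pays $t_k\eta_k(K)^2$, so
$$\sum_{K\in T_k\cap S}a_k(K)\ge(\theta'-\theta)\,t_k\eta_k^2 .$$
The left sides sum over $k$ to at most $\#S$. ∎

## 3. The contact problem

### 3.1 Setting

Let $d\in\{2,3\}$, and let $\Omega_1,\Omega_2$ be disjoint bounded Lipschitz polytopes with $\partial\Omega_1\cap\partial\Omega_2=\overline\Gamma$. Here $\Gamma$ is an open interval or Lipschitz polygon in $\{x_d=0\}$. Each body is clamped on a closed part of its boundary that has positive measure and is disjoint from $\overline\Gamma$. The rest of the boundary outside $\Gamma$ is traction free.

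Let $V$ be the space of pairs $v=(v_1,v_2)$ of $H^1$ displacements that vanish on the clamped parts. The stress is $\Sigma(v)=\mathbb C_i\varepsilon(v_i)$ in $\Omega_i$, with constant positive definite elasticity tensors $\mathbb C_i$. Put $a(v,w)=(\Sigma(v),\varepsilon(w))$. By Korn's inequality, $\|v\|_a=a(v,v)^{1/2}$ is equivalent to the $H^1$ norm on $V$.

With outer normals $n_i$, define on $\Gamma$ the normal jump, the gap and the pressures by
$$[v]=-v_1\cdot n_1-v_2\cdot n_2,\qquad g(v)=g_0+[v],\qquad \sigma_i(v)=-n_i\cdot\mathbb C_i\varepsilon(v_i)n_i .$$
The initial gap $g_0$ is a polynomial. In [13] it is zero.

Given $f\in L^2$, let $u$ minimise $\frac12a(v,v)-(f,v)$ subject to $g(v)\ge0$, and write $g=g(u)$. The contact pressure $\lambda\in H^{1/2}(\Gamma)'$ satisfies
$$a(u,v)=(f,v)+\langle\lambda,[v]\rangle\quad(v\in V),\qquad g\ge0,\quad\lambda\ge0,\quad\langle\lambda,g\rangle=0. \tag{4}$$

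### 3.2 Refinement

A mesh is now a union $T=T^1\cup T^2$ of conforming meshes of the two bodies. Each initial mesh resolves the boundary parts and satisfies the condition of [19] on refinement edges. The two meshes need not match on $\Gamma$.

From now on we use the equivalent size $h_K=2^{-(\operatorname{lev}K)/d}$. We often use that a ball of radius $Ch_K$ meets boundedly many nodes of the level of $K$.

Fix an integer $L\ge1$. A mesh is *balanced* if intersecting elements of different bodies differ in level by at most $L$. Let Bisect$(K)$ produce the smallest conforming refinement, in the body containing $K$, in which $K$ is bisected. The refinement step processes in turn each marked element $M$ that is still present:

> Call Bisect$(M)$. Then, while there are intersecting elements $K,K'$ of different bodies with $\operatorname{lev}K'<\operatorname{lev}K-L$, call Bisect$(K')$.

**Lemma 2.** *This procedure terminates, produces balanced meshes, and satisfies (2).*

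*Proof.* We adapt the argument of [3]. We claim that, for a constant $C'$, every element $K$ created while processing $M$ satisfies
$$\operatorname{lev}K\le\operatorname{lev}M+1,\qquad\operatorname{dist}(K,M)\le C'h_K. \tag{5}$$
For a single call of Bisect this is [19, Theorems 5.1 and 5.2].

In a pair $K,K'$ that triggers a further call, the finer element $K$ is new, because the mesh was balanced before $M$ was processed. If Bisect$(K')$ creates $K''$, then $\operatorname{lev}K''\le\operatorname{lev}K-1$. By induction,
$$\operatorname{dist}(K'',M)\le Ch_{K''}+C'h_K\le(C+2^{-1/d}C')h_{K''}.$$
This proves (5) for large $C'$. The bound on levels implies termination.

Now let $K_0\in T_\ell\setminus T_0$, and let $K_{i+1}$ be the marked element whose processing created $K_i$. These elements are distinct, and the chain ends in $T_0$. So there is a first $j\ge1$ with $h_{K_1}+\dots+h_{K_j}\ge h_{K_0}$. By (5), each of $K_1,\dots,K_j$ is a marked element $M$ with
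$$h_M\le2h_{K_0},\qquad \operatorname{dist}(K_0,M)\le Ch_{K_0}.$$
Thus the sum of $h_M/h_{K_0}$ over all such $M$ is at least $1$. For fixed $M$, the sum of $h_M/h_{K_0}$ over all such $K_0$ is bounded, since there are boundedly many on each level. Summing over $K_0$ proves (2). ∎

### 3.3 Nitsche's method and the estimator

Let $V(T)\subset V$ consist of the piecewise polynomials of degree $p$. Let $T$ be balanced, and let $h$ be the mesh-size function of $T^2$ on $\Gamma$. Choose a pointwise convex combination $\bar\sigma$ of $\sigma_1$ and $\sigma_2$, and a penalty function $\beta\simeq\gamma/h$, where $\gamma\ge1$.

The discrete solution $u_T\in V(T)$, with $g_T=g(u_T)$, satisfies
$$\lambda_T=(\bar\sigma(u_T)-\beta g_T)_+,\qquad a(u_T,v)+b_T(v)=(f,v)+(\lambda_T,[v])_\Gamma \tag{6}$$
for all $v\in V(T)$. About the term $b_T$ we assume only that
$$|b_T(v)|\lesssim\gamma^{-1}\|v\|_a\sum_{i=1}^2\|h^{1/2}(\lambda_T-\sigma_i(u_T))\|_\Gamma\qquad(v\in V(T)). \tag{7}$$

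By the discrete trace inequality, (7) holds for
$$b_T(v)=\vartheta\,(\beta^{-1}(\lambda_T-\bar\sigma(u_T)),\bar\sigma(v))_\Gamma,\qquad|\vartheta|\le1 .$$
This is the family of [9], and $\vartheta=1$ gives formulations 2 and 3 of [13]. Formulation 1 of [13] also satisfies (7). There, with mesh sizes $h_i$ and shear moduli $\mu_i$,
$$b_T(v)=\gamma^{-1}\sum_i(h_i\mu_i^{-1}(\lambda_T-\sigma_i(u_T)),\sigma_i(v))_\Gamma .$$
These methods are well posed for large $\gamma$. Our estimates apply to any solution of (6).

For a vertex $z$ of the mesh that $T^2$ induces on $\overline\Gamma$, let $\psi_z$ be its hat function on $\overline\Gamma$ and $\omega_z$ its support. Call $z$ *open* if $\lambda_T=0$ and $g_T\ge0$ almost everywhere on $\omega_z$, and *active* otherwise. Let $\Gamma_T$ be the union of the $\omega_z$ with $z$ active.

For $K\in T^i$ define
$$\begin{aligned}\eta_T(K)^2={}&h_K^2\|f+\operatorname{div}\Sigma(u_T)\|_K^2+h_K\|J\|_{\partial K}^2\\&+h_K^{-1}\|g_T\|^2_{\partial K\cap\Gamma_T}+h_K\|\nabla_\Gamma g_T\|^2_{\partial K\cap\Gamma_T}.\end{aligned}$$
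Here $J$ is the traction jump on interior facets, the traction on traction-free facets, zero on clamped facets, and $\Sigma(u_T)n_i+\lambda_Tn_i$ on $\Gamma$.

The second line replaces both the complementarity term and the penetration term of [13]. It also avoids the inverse inequality for $(g_T)_-$ used there. That inequality fails for negative parts of polynomials: $(x^2-t^2)_-$ has $H^{1/2}$ seminorm of order $t^2$, but $L^2$ norm of order $t^{5/2}$.

### 3.4 The result

For $n,N\ge1$ and $s>0$, put
$$E_n=\min_{|T|<n}\ \min_{v\in V(T)}\bigl(\|u-v\|_a+\operatorname{osc}(T)\bigr),$$
$$A_s(N)=\|u\|_a+\|g_0\|_\Gamma+\max_{n\le N}n^sE_n .$$
The competitors in $E_n$ need not satisfy any contact condition, and their meshes need not be balanced.

**Theorem B.**

*(i) On every balanced mesh,*
$$\|u-u_T\|_a+\|\lambda-\lambda_T\|_{H^{1/2}(\Gamma)'}+\operatorname{osc}(T)\lesssim\eta_T .$$

*(ii) There is $\gamma_0$, and for each $\gamma\ge\gamma_0$ there is $\theta_0>0$, with the following property. Run the adaptive loop with the marking of §2.3, where $0\le\theta\le\theta_0$, and the refinement of §3.2. Let $s>0$, with $s<1$ if $d=3$. Then for every integer $N\ge1$ some iterate satisfies*
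$$|T_\ell|\le CN,\qquad\eta_\ell\le CA_s(N)N^{-s},$$
*where $C$ may depend on $s$ and $\gamma$.*

Since $E_n\to0$, we have $A_s(N)N^{-s}\to0$. So the loop reaches $\eta_\ell\le\mathrm{tol}$ for every $\mathrm{tol}>0$. If $E_n=O(n^{-s})$, so that $A_s=\sup_NA_s(N)<\infty$, then the first such iterate has
$$|T_\ell|\le C\bigl(1+(A_s/\mathrm{tol})^{1/s}\bigr).$$

Hidden constants depend on the geometry, $T_0$, $L$, $p$, $\deg g_0$, the $\mathbb C_i$, and the constants in $\beta\simeq\gamma/h$ and (7). They do not depend on $f$, on the coefficients of $g_0$, on the mesh, or on $\gamma$.

## 4. Reliability

Fix a balanced mesh $T$ and put $e=u-u_T$. For each vertex $z$ as above we use the following notation.

- $K_z\in T^2$ is an element containing $z$, and $h_z=h_{K_z}$.
- $U_z$ is the union of the facets of $T^2$ in $\overline\Gamma$ that meet $\omega_z$.
- $T_z$ consists, for $i=1,2$, of the elements of $T^i$ that touch an element of $T^i$ meeting $U_z$. Their union is $\Omega_z$.

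By balance and shape regularity, $T_z$ has boundedly many elements, all of size $\simeq h_z$. The sets $\Omega_z$ have bounded overlap, and $\operatorname{dist}(\omega_z,\Gamma\setminus U_z)\gtrsim h_z$.

Using the Slobodeckij seminorm, put
$$\|\varphi\|_z^2=h_z^{-1}\|\varphi\|_{U_z}^2+|\varphi|^2_{H^{1/2}(U_z)} .$$
The usual multiplier and interpolation inequalities give
$$\|\psi_z\varphi\|_z\lesssim\|\varphi\|_z,\qquad\|\psi_z\varphi\|_z^2\lesssim h_z^{-1}\|\varphi\|^2_{\omega_z}+h_z\|\nabla_\Gamma\varphi\|^2_{\omega_z}. \tag{8}$$

We also use the *bubble estimates* [21]. Let $w$ be continuous in each body and piecewise polynomial of degree $p$. Consider its element residuals, interior traction jumps, tractions on free facets and tangential tractions on $\Gamma$, weighted as in $\eta_T$. Each is bounded by a multiple of $\|\nabla(u-w)\|+\operatorname{osc}$ on the adjacent elements. Contact plays no role here, because the test functions have $[v]=0$.

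**Lemma 3.** *(a) If $v$ is $H^1$ in each body and $c$ is the mean of $[v]$ on $U_z$, then $\|[v]-c\|_z\lesssim\|\nabla v\|_{\Omega_z}$.*

*(b) For $w$ as above, $i=1,2$ and $\varphi\in H^{1/2}(\Gamma)$,*
$$|\langle\lambda-\sigma_i(w),\psi_z\varphi\rangle|\lesssim\bigl(\|\nabla(u-w)\|_{\Omega_z}+\operatorname{osc}(T_z)\bigr)\|\psi_z\varphi\|_z .$$

*Proof.* (a) Subtract from $v_i$ its mean on $\Omega_z\cap\Omega_i$. Multiply by a sum of hat functions that equals $1$ on $U_z$ and is supported in $\Omega_z$. The trace theorem on $\Omega_i$ and Poincaré's inequality on the patch give $|v_i|_{H^{1/2}(U_z)}\lesssim\|\nabla v\|_{\Omega_z}$. For a function of mean zero, the seminorm controls $\|\cdot\|_z$.

(b) We have $\|\psi_z\varphi\|_{H^{1/2}(\Gamma)}\lesssim\|\psi_z\varphi\|_z$. Extend $\psi_z\varphi$ to $\{x_d=0\}$, boundedly in $L^2$ and $H^{1/2}$, and then to $\mathbb R^d$ by the Poisson kernel. The result $\tilde\varphi$ satisfies
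$$\|\nabla\tilde\varphi\|_{\mathbb R^d}\lesssim\|\psi_z\varphi\|_z,\qquad\sup_{x_d}\|\tilde\varphi(\cdot,x_d)\|_{\mathbb R^{d-1}}\lesssim\|\psi_z\varphi\|_\Gamma .$$

Let $\chi$ be the sum of the hat functions of $T^i$ at the vertices of its facets in $\overline\Gamma$ that meet $\omega_z$. Put $v_i=-\chi\tilde\varphi n_i$, with $n_i$ the constant normal on $\Gamma$, and let $v$ vanish in the other body. Then $v\in V$ is supported in $\Omega_z$, and
$$[v]=\psi_z\varphi,\qquad \|\nabla v\|_{\Omega_z}+h_z^{-1}\|v\|_{\Omega_z}\lesssim\|\psi_z\varphi\|_z .$$
By (4) and elementwise integration by parts, $\langle\lambda-\sigma_i(w),\psi_z\varphi\rangle$ equals $a(u-w,v)$ plus the element, interior-facet and free-facet residuals of $w$ tested with $v$. The bubble estimates finish the proof. ∎

**Proof of Theorem B(i).** Let $\operatorname{Res}(v)=(f,v)+(\lambda_T,[v])_\Gamma-a(u_T,v)$. Then
$$a(e,v)=\langle\lambda-\lambda_T,[v]\rangle+\operatorname{Res}(v)\qquad(v\in V). \tag{9}$$
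Let $\Pi:V\to V(T)$ be the Scott–Zhang projection in each body. By (6), $\operatorname{Res}(\Pi v)=b_T(\Pi v)$. Integration by parts gives
$$|\operatorname{Res}(v-\Pi v)|\lesssim\sum_{K\in T}\eta_T(K)\bigl(h_K^{-1}\|v-\Pi v\|_K+\|\nabla(v-\Pi v)\|_K\bigr). \tag{10}$$
Together with (7), this shows $|\operatorname{Res}(v)|\lesssim\eta_T\|v\|_a$.

Taking $v=e$ in (9) gives
$$\|e\|_a^2=\sum_zX_z+\operatorname{Res}(e),\qquad X_z=\langle\lambda-\lambda_T,\psi_z(g-g_T)\rangle. \tag{11}$$
The numbers $\langle\lambda,\psi_zg\rangle$ are nonnegative and sum to zero, so
$$\langle\lambda,\psi_zg\rangle=0\quad\text{for every }z. \tag{12}$$

If $z$ is open, then $X_z=-\langle\lambda,\psi_zg_T\rangle\le0$. If $z$ is active, then $X_z\le-\langle\lambda-\lambda_T,\psi_zg_T\rangle$. We estimate this by (8) and Lemma 3(b) with $w=u_T$, noting that $\operatorname{osc}(\{K\})\le\eta_T(K)$. In both cases
$$X_z\le C\bigl(\|\nabla e\|_{\Omega_z}+\eta_T(T_z)\bigr)\eta_T(T_z). \tag{13}$$
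Summation gives $\|e\|_a\lesssim\eta_T$. The bound for $\lambda-\lambda_T$ follows from (9), since $[\,\cdot\,]:V\to H^{1/2}(\Gamma)$ has a bounded right inverse. ∎

## 5. Comparison with an arbitrary competitor

To apply Lemma 1, we need one set of nodes that carries a fixed share of the estimator on every mesh where the estimator is still large. The difficulty is that a polynomial gap or pressure can have the wrong sign on a very small set. We introduce a defect that accounts for this.

### 5.1 The defect

Let $\mathcal F$ be the set of all nodes of body 2 that meet $\overline\Gamma$. For $K\in\mathcal F$, fix $x_K\in K\cap\overline\Gamma$ and put
$$B_K=B(x_K,\Lambda h_K),\qquad D_K=B_K\cap\{x_d=0\}.$$
Choose $\Lambda$ so large that $B_{K'}\subset B_K$ whenever $K'\in\mathcal F$ is a child of $K$, and that $B_{K_z}$ contains the $h_z$-neighbourhood of $\Omega_z$ for every balanced mesh. Integrals over $B_K$ are taken over its intersection with the bodies.

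Let $\pi_Kv$ be a pair of vector polynomials of degree $p$, one for each body, that minimises
$$\delta_K(v)=\|\nabla(v-\pi_Kv)\|_{B_K}.$$
Its gradient is an orthogonal projection of $\nabla v$. Each $B_K\cap\Omega_i$ contains a ball of radius $\gtrsim h_K$, so the usual norm equivalences for polynomials hold uniformly.

Let $W$ be a scalar or vector polynomial on $\{x_d=0\}$. Put $|W|_K=\sup_{D_K}|W|$ and $\operatorname{var}_KW=\sup_{x,y\in D_K}|W(x)-W(y)|$, and define
$$\Phi_K(W)=h_K^{d/2}\begin{cases}(4\operatorname{var}_KW-|W|_K)_+&\text{if }D_K\subset\Gamma,\\ |W|_K&\text{otherwise.}\end{cases}$$
Clearly
$$|\Phi_K(W)-\Phi_K(W')|\le9h_K^{d/2}|W-W'|_K. \tag{14}$$
If $h_K^{d/2}|W|_K>\Phi_K(W)$, then $D_K\subset\Gamma$ and $\operatorname{var}_KW<\frac12|W|_K$. In that case there is a unit vector $\xi$ such that
$$D_K\subset\Gamma\quad\text{and}\quad\xi\cdot W\ge\tfrac12|W|_K\ \text{ on }D_K. \tag{15}$$

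The *defect* of $v$ at $K$ is
$$\zeta_K(v)=\delta_K(v)+\Phi_K\bigl(\nabla_\Gamma g(\pi_Kv)\bigr)+\Phi_K\bigl(\sigma_2(\pi_Kv)\bigr).$$

### 5.2 The local estimate

Define the contact residual
$$r=\lambda_T-\bar\sigma(u_T)=-\min\{\bar\sigma(u_T),\beta g_T\}.$$
For a given $v\in V$, put
$$\epsilon_z=\|\nabla(u-v)\|_{\Omega_z}+\operatorname{osc}(T_z)+\zeta_{K_z}(v),$$
$$y_z=\|\nabla e\|_{\Omega_z}+\epsilon_z,\qquad R_z=h_z^{1/2}\|r\|_{U_z}.$$

**Lemma 4.** *For every $z$ and $i=1,2$,*
$$h_z^{1/2}\|\lambda_T-\sigma_i(u_T)\|_{\omega_z}\lesssim y_z+R_z, \tag{16}$$
$$X_z+\int_\Gamma\psi_z\beta^{-1}r^2\le C\gamma^{-1}y_zR_z+C\epsilon_z(y_z+R_z). \tag{17}$$
*If $z$ is active, then also*
$$h_z^{-1/2}\|g_T\|_{\omega_z}+h_z^{1/2}\|\nabla_\Gamma g_T\|_{\omega_z}\lesssim y_z+R_z. \tag{18}$$

*Proof.* Divide lengths by $h_z$, multiply displacements and gaps by $h_z^{d/2-1}$, and multiply $\beta$ by $h_z$. The quantities in Lemma 3 and in (16)–(18) are invariant. So we may assume $h_z=1$, and then $\beta\simeq\gamma\ge1$.

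We drop the index $z$ except in $\|\cdot\|_z$, and write $K=K_z$ and $\pi=\pi_Kv$. All polynomials below have bounded degree, so their norms on $\omega$, $U$ and $D_K$ are equivalent. Note that $(g_T)_-\lesssim|r|$.

*Step 1: polynomial models.* Put $Q=\sigma_2(\pi)$. Since $\|\nabla(u-\pi)\|_{\Omega_z}\le\epsilon$, Lemma 3(b) gives
$$|\langle\lambda-Q,\psi\varphi\rangle|\lesssim\epsilon\|\varphi\|_z. \tag{19}$$
The same holds with $\sigma_1(\pi)$ in place of $Q$. Testing the difference with $\varphi=\sigma_1(\pi)-Q$ shows $|\sigma_1(\pi)-Q|_K\lesssim\epsilon$.

Elementwise inverse estimates give $\|\nabla(u_T-\pi)\|_{L^\infty(\Omega_z)}\lesssim y$. Hence
$$\|\sigma_i(u_T)-Q\|_{L^\infty(U)}\lesssim y\qquad(i=1,2). \tag{20}$$
The same bound holds for $\bar\sigma(u_T)$, and (16) follows.

By Lemma 3(a) and the same inverse estimate, there are polynomials $P$ and $P_T$, each equal to $g(\pi)$ plus a constant, with
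$$\|g-P\|_z\lesssim\epsilon,\qquad\|g_T-P_T\|_{W^{1,\infty}(U)}\lesssim y. \tag{21}$$

*Step 2: an inequality for the gap.* We show that every polynomial $S=g(\pi)+\text{const}$ satisfies
$$|S|_K\lesssim(\min_\omega S)_++\|S_-\|_U+\epsilon. \tag{22}$$
Let $G=|\nabla_\Gamma S|_K$ and $\mu=\min_\omega S=S(x_0)$.

If $G>\epsilon$, then (15) applies to $\nabla_\Gamma S$. In particular, $U$ contains a disc of fixed radius $2c$ about $x_0$. On the disc of radius $c/4$ about $x_0-c\xi$ we have $S\le\mu-cG/4$. So, whether or not $G>\epsilon$,
$$G\lesssim\mu_++\|S_-\|_U+\epsilon .$$
Since $S\le\mu+CG$ on $U$, we also have $\mu_-\lesssim\|S_-\|_U+G$. Finally $|S|_K\le|\mu|+CG$, which proves (22).

*Step 3: proof of (18).* Let $z$ be active and $\mu=\min_\omega P_T$. On a subset of $\omega$ of positive measure, $g_T<0$ or $\beta g_T<\bar\sigma(u_T)$. By (20) and (21), $\mu\le C(|Q|_K+y)$.

On a fixed fraction of $\omega$ we have $|Q|\gtrsim|Q|_K$. There, again by (20) and (21),
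$$|r|\ge\min\{|\bar\sigma(u_T)|,\beta|g_T|\}\ge c\mu_+-Cy .$$
Hence $\mu_+\lesssim y+R$. Also $\|(P_T)_-\|_U\lesssim y+R$. Now (22) gives $|P_T|_K\lesssim y+R$, and (21) gives (18).

*Step 4: a complementary pair.* Let $\bar e$ be the mean of $g-g_T$ on $U$, and let $\lambda_z=\langle\lambda,\psi\rangle\ge0$. We construct a polynomial $\hat\lambda$ and a function $\hat g$, both nonnegative on $\omega$ and with $\hat\lambda\hat g=0$, such that
$$|\hat\lambda-Q|_K+\|g-\hat g\|_U\lesssim\epsilon,\qquad\bar e\,\langle\lambda-\hat\lambda,\psi\rangle\le C\epsilon(\epsilon+R). \tag{23}$$
The reason is that either the exact gap or the exact pressure is small. A related alternative underlies [12]. Let $C_0\ge1$ be a sufficiently large constant.

*Case 1: $|Q|_K>C_0\epsilon$.* By (15), $Q$ has one sign and $|Q|\ge\frac12|Q|_K$ on $D_K$. By (19), $(Q,\psi)_\Gamma\ge-C\epsilon$, so the sign is positive. By (12) and (19),
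$$\tfrac12|Q|_K\,(g,\psi)_\Gamma\le\langle Q-\lambda,\psi g\rangle\lesssim\epsilon\|g\|_z .$$
By (21) and norm equivalence,
$$\|g\|_z\lesssim(|P|,\psi)_\Gamma+\epsilon\lesssim(g,\psi)_\Gamma+\epsilon\lesssim C_0^{-1}\|g\|_z+\epsilon .$$
For large $C_0$ this gives $\|g\|_z\lesssim\epsilon$. Take
$$\hat g=0,\qquad\hat\lambda=\frac{\lambda_z}{(Q,\psi)_\Gamma}\,Q .$$
Then $\langle\lambda-\hat\lambda,\psi\rangle=0$ and $|\hat\lambda-Q|_K\lesssim|\langle\lambda-Q,\psi\rangle|\lesssim\epsilon$. So (23) holds.

*Case 2: $|Q|_K\le C_0\epsilon$.* Take $\hat g=g$ and $\hat\lambda=0$. Now (19) gives $|\langle\lambda,\psi\varphi\rangle|\lesssim\epsilon\|\varphi\|_z$, and in particular $\lambda_z\lesssim\epsilon$. By positivity of $\lambda$, (12) and (21),
$$\lambda_z\min_\omega P\le\langle\lambda,\psi(P-g)\rangle\le C\epsilon^2 .$$
Since $g\ge0$, we have $\|P_-\|_U\lesssim\epsilon$. Hence (22) yields $\lambda_z|P|_K\lesssim\epsilon^2$. As $\bar e\le|P|_K+C(\epsilon+R)$, we obtain (23).

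*Step 5: proof of (17).* Split
$$X=\langle\lambda-\hat\lambda,\psi(g-g_T)\rangle+(\hat\lambda-\lambda_T,\psi(g-\hat g))_\Gamma+(\hat\lambda-\lambda_T,\psi(\hat g-g_T))_\Gamma .$$
In the first term write $g-g_T=([e]-\bar e)+\bar e$. By Lemma 3(a), (19) and (23), this term is at most $C\epsilon(y+R)$.

By (20) and (23), $|\hat\lambda-\lambda_T+r|\lesssim y$ on $\omega$. So the second term is also at most $C\epsilon(y+R)$.

For the third term we use monotonicity, as in [8]. The function
$$\tilde g=g_T+r/\beta=(g_T-\bar\sigma(u_T)/\beta)_+$$
is nonnegative and satisfies $\lambda_T\tilde g=0$. Hence $(\hat\lambda-\lambda_T)(\hat g-\tilde g)\le0$ on $\omega$. The third term is therefore at most
$$(\hat\lambda-\lambda_T,\psi r/\beta)_\Gamma\le-\int_\Gamma\psi\beta^{-1}r^2+C\gamma^{-1}yR .\qquad∎$$

### 5.3 The global estimate

For a finite set $I$ of nodes, let $I^+$ consist of the nodes $K'$ for which some $K\in I$ satisfies
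$$|\operatorname{lev}K-\operatorname{lev}K'|\le L',\qquad\operatorname{dist}(K,K')\le L'h_K .$$
Fix $L'$ so large that two properties hold in every balanced mesh $T$: all elements touching an element of $T\cap I$ lie in $I^+$, and $T_z\subset I^+$ whenever $K_z\in I$. We have $\#I^+\lesssim\#I$.

**Proposition 5.** *There is $\gamma_0$ such that the following holds for $\gamma\ge\gamma_0$. Let $T^*$ be a mesh, $v\in V(T^*)$, and let $I\supset I(T^*)$ be a finite set of nodes. Put*
$$\mathcal E=\|u-v\|_a+\operatorname{osc}(T^*)+\Bigl(\sum_{K\in\mathcal F\setminus I}\zeta_K(v)^2\Bigr)^{1/2}.$$
*Then every balanced mesh $T$ satisfies*
$$\eta_T\lesssim\gamma\bigl(\eta_T(T\cap I^+)+\mathcal E\bigr).$$

*Proof.* Put
$$Z=\eta_T(T\cap I^+)+\mathcal E,\qquad R=\|h^{1/2}r\|_\Gamma,\qquad Y=\|e\|_a+R+Z .$$
Every element of $T\setminus I$ lies in an element of $T^*$. Hence $\operatorname{osc}(T)\le Z$.

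Call $z$ *good* if $K_z\notin I$, and *bad* otherwise. Bounded overlap gives
$$\sum_{z\text{ good}}\epsilon_z^2+\sum_{z\text{ bad}}\eta_T(T_z)^2\lesssim Z^2,\qquad\sum_zR_z^2\lesssim R^2 .$$
Combining this with the bubble estimates, and with (16) and (18) at good vertices, we obtain
$$\eta_T\lesssim Y. \tag{24}$$

Next use (17) at good vertices. At bad vertices use (13) and $\int_\Gamma\psi_z\beta^{-1}r^2\lesssim\eta_T(T_z)^2$. Summing,
$$\sum_zX_z+c\gamma^{-1}R^2\le C\gamma^{-1}\|e\|_aR+CZY .$$

If $K\in T\setminus I^+$, then $v$ is a polynomial on every element touching $K$. So $\Pi v=v$ on $K$, and $e-\Pi e=(u-v)-\Pi(u-v)$ there. By (10), (7) and (24),
$$|\operatorname{Res}(e)|\lesssim Z\|e\|_a+\eta_TZ+\gamma^{-1}\eta_T\|e\|_a\lesssim ZY+\gamma^{-1}Y\|e\|_a .$$
Inserting both bounds in (11) gives
$$\|e\|_a^2+c\gamma^{-1}R^2\le C\gamma^{-1}\|e\|_a(\|e\|_a+R)+CZY .$$

The constants here do not depend on $\gamma$. By Young's inequality, the first term on the right is at most $\frac c2\gamma^{-1}R^2+C'\gamma^{-1}\|e\|_a^2$. It can be absorbed for $\gamma\ge\gamma_0=\max\{1,2C'\}$. Then $Y^2\lesssim\gamma ZY$, and (24) completes the proof. ∎

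## 6. The defects do not lower the rate

Fix $s$ as in Theorem B. We can choose $q$ with
$$\frac{2(d-2)}d<q\le1,\qquad\frac1q>s+\frac12. \tag{25}$$
This is the only place where $s<1$ is needed for $d=3$. Constants in this section may depend on $s$ and $q$.

**Lemma 6.** *There is an integer $m\ge1$ such that, for all $K\in\mathcal F$ and all polynomials $W$ of degree at most $\max\{p,\deg g_0\}$ with at most $d-1$ components,*
$$\sum_{K'}\Phi_{K'}(W)^q\le\tfrac12\Phi_K(W)^q .$$
*The sum is over the descendants $K'\in\mathcal F$ of $K$ with $\operatorname{lev}K'=\operatorname{lev}K+m$.*

*Proof.* Scale so that $h_K=1$, and put $\kappa=2^{-m/d}=h_{K'}$.

Suppose first that $|W|_K>\Phi_K(W)$. By (15), $D_{K'}\subset\Gamma$ and $|W|_{K'}\ge\frac12|W|_K$. Markov's inequality gives $\operatorname{var}_{K'}W\lesssim\kappa|W|_K$. So $\Phi_{K'}(W)=0$ when $m$ is large.

Otherwise (14) gives $\Phi_{K'}(W)\le9\kappa^{d/2}\Phi_K(W)$. We claim that at most $C\kappa^{2-d}$ of these numbers are nonzero. This bound holds for the discs $D_{K'}$ that meet $\partial\Gamma$.

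On any other disc, $\Phi_{K'}(W)>0$ means $\operatorname{var}_{K'}W>\frac14|W|_{K'}$. Then some component $w$ of $W$ and some tangential direction $j$ satisfy $|\partial_jw|_{K'}\gtrsim\kappa^{-1}|W|_{K'}>0$. By Markov's inequality,
$$|\partial_jw|>c\kappa^{-1}|w| \tag{26}$$
on a fixed fraction of $D_{K'}$.

Consider a line in direction $j$. If $w$ vanishes identically on it, (26) holds nowhere on it. Otherwise, with $t_\nu$ the complex roots of $w$ on that line,
$$|w'(t)/w(t)|\le\sum_\nu|t-t_\nu|^{-1},$$
so (26) holds on a set of length $\lesssim\kappa$. By Fubini's theorem, (26) holds on a subset of $D_K$ of measure $\lesssim\kappa$. The discs $D_{K'}$ have measure $\simeq\kappa^{d-1}$ and bounded overlap, which proves the claim.

The sum is thus at most $C\kappa^{qd/2-(d-2)}\Phi_K(W)^q$. The exponent is positive by (25), so a large $m$ suffices. ∎

Fix this $m$. For $K\in\mathcal F$ with $\operatorname{lev}K\ge m$, let $\hat K\in\mathcal F$ be its ancestor $m$ levels up, and put
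$$\Delta_K(w)=\|\nabla(\pi_Kw-\pi_{\hat K}w)\|_{B_K}.$$
Call $K\in\mathcal F$ *coarse* for a mesh $T^*$ if $B_K$ meets an element of $T^*$ of level greater than $\operatorname{lev}K$, and *fine* otherwise. If $K$ is coarse, then $B_K$ meets a node of $I(T^*)$ of the same level as $K$. So there are at most $C|T^*|$ coarse nodes.

**Lemma 7.** *For every mesh $T^*$ and every $w\in V(T^*)$,*
$$\sum_{K\text{ fine}}\delta_K(w)^q+\sum_{K\in\mathcal F,\ \operatorname{lev}K\ge m}\Delta_K(w)^q\lesssim(\#T^*)^{1-q/2}\|w\|_a^q .$$

*Proof.* Let $K$ be fine. If $B_K\cap\Omega_i$ lies in one element of $T^*$, then body $i$ contributes nothing to $\delta_K(w)$. Otherwise its contribution is at most the sum of
$$\|\nabla w\|_{B_K\cap K^*}\lesssim(h_K/h_{K^*})^{d/2}\|\nabla w\|_{K^*}$$
over the elements $K^*\in T^*$ of that body that meet $B_K$.

For each such $K^*$, the point $x_K$ lies within $Ch_K$ of a $(d-2)$-dimensional face of $K^*$. To see this, join an interior point of $B_K\cap K^*$ to a point of $(B_K\cap\Omega_i)\setminus K^*$ by a path in the Lipschitz domain $\Omega_i$ of length $\lesssim h_K$. The path leaves $K^*$ at a point $x$ of an interior facet $F$. Shape regularity of the two elements sharing $F$ gives
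$$\operatorname{dist}(x,\partial F)\lesssim\operatorname{dist}(x,\partial\Omega_i)\le|x-x_K|\lesssim h_K .$$

A given $K^*$ therefore occurs for at most $C(h_{K^*}/h_K)^{d-2}$ nodes $K$ on each level, and only when $h_K\le h_{K^*}$. The sum over levels converges by (25). With Hölder's inequality,
$$\sum_{K\text{ fine}}\delta_K(w)^q\lesssim\sum_{K^*\in T^*}\|\nabla w\|_{K^*}^q\lesssim(\#T^*)^{1-q/2}\|w\|_a^q .$$

The projection property gives $\Delta_K(w)\le\delta_{\hat K}(w)$. Each $\hat K$ occurs at most $2^m$ times, so this settles the terms with $\hat K$ fine.

There remain at most $C\#T^*$ terms with $\hat K$ coarse. Put $\nu_K=\|\nabla\pi_Kw\|_{B_K}$, so that $\Delta_K(w)\le\nu_K+\nu_{\hat K}$. Since $\nu_K^2=(\nabla w,\nabla\pi_Kw)_{B_K}$, norm equivalence and the Cauchy–Schwarz inequality give
$$\nu_K^2\lesssim h_K^{-d}\|\nabla w\|^2_{L^1(B_K)}\lesssim\int_{B_K}|\nabla w|^2\,(|x_d|/h_K)^{1/2}\,dx .$$
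A point $x$ lies in boundedly many balls $B_K$ per level, and only when $h_K\ge|x_d|/\Lambda$. Summing a geometric series gives $\sum_{K\in\mathcal F}\nu_K^2\lesssim\|w\|_a^2$. Hölder's inequality now bounds the remaining terms. ∎

**Proposition 8.** *For every $N\ge1$ there are $T^*$, $v$ and $I$ as in Proposition 5 with*
$$\#I\lesssim N,\qquad\mathcal E\lesssim A_s(N)N^{-s}.$$

*Proof.* We may assume $N=2^n$. Write $A=A_s(N)$. For $0\le j\le n$, let $v_j$ attain $E_{2^j}$, and let $T_j^*$ be the overlay of the meshes belonging to $v_0,\dots,v_j$. Then $\#T_j^*\lesssim2^j$. With $v_{-1}=0$,
$$w_j=v_j-v_{j-1}\in V(T_j^*),\qquad\|w_j\|_a\lesssim A2^{-js}.$$
Take $T^*=T_n^*$ and $v=v_n=\sum_jw_j$. Then $\|u-v\|_a+\operatorname{osc}(T^*)\le AN^{-s}$.

Below, "fine" refers to $T^*$. A fine node is also fine for every $T_j^*$. Since $\delta_K$ and $\Delta_K$ are seminorms and $q\le1$, Lemma 7 and (25) give
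$$\sum_{K\text{ fine}}\delta_K(v)^q+\sum_K\Delta_K(v)^q\lesssim A^q\sum_{j\le n}2^{j(1-q/2-sq)}\lesssim A^qN^{1-q/2-sq}. \tag{27}$$

Let $W_K$ denote either $\nabla_\Gamma g(\pi_Kv)$ or $\sigma_2(\pi_Kv)$. By (14) and norm equivalence,
$$\Phi_K(W_K)^q\le\Phi_K(W_{\hat K})^q+C\Delta_K(v)^q\qquad(\operatorname{lev}K\ge m).$$
The boundedly many nodes of level below $m$ satisfy $\Phi_K(W_K)\lesssim\|v\|_a+\|g_0\|_\Gamma\lesssim A$.

Let $S_k$ be the finite sum of $\Phi_K(W_K)^q$ over the nodes of $\mathcal F$ of level at most $k$. Lemma 6 and (27) give
$$S_k\le\tfrac12S_k+CA^qN^{1-q/2-sq}.$$
Absorb the first term, let $k\to\infty$, and use (27) again. This yields
$$\Bigl(\sum_{K\text{ fine}}\zeta_K(v)^q\Bigr)^{1/q}\lesssim AN^{1/q-1/2-s}.$$

Let $I$ consist of $I(T^*)$, the coarse nodes, and $N$ fine nodes with the largest defects. Then $\#I\lesssim N$. After the $N$ largest terms of a sequence are removed, its $\ell^2$ norm is at most $N^{1/2-1/q}$ times its original $\ell^q$ norm (Stechkin's inequality). Hence
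$$\Bigl(\sum_{K\in\mathcal F\setminus I}\zeta_K(v)^2\Bigr)^{1/2}\lesssim AN^{-s}.\qquad∎$$

## 7. Proof of Theorem B(ii)

Fix $\gamma\ge\gamma_0$. By Proposition 5 there is $C_*\ge1$, independent of $s$ and $N$, such that
$$\eta_T^2\le C_*\bigl(\eta_T(T\cap I^+)^2+\mathcal E^2\bigr)$$
on every balanced mesh. Put $\theta_0=1/(4C_*)$. Given $s$ and $N$, take $I$ and $\mathcal E$ from Proposition 8.

Suppose that $\eta_k^2>2C_*\mathcal E^2$ for all $k<\ell$. Then
$$\eta_k(T_k\cap I^+)^2\ge\frac{\eta_k^2}{2C_*}\qquad(k<\ell).$$
Every $M_k$ is nonempty, so Lemma 1 with $S=I^+$ gives
$$\ell\le\sum_{k<\ell}\#M_k\le4C_*\#I^+\le CN .$$
Hence there is a first index $\ell$ with $\eta_\ell^2\le2C_*\mathcal E^2$, and the last display holds for it. Lemma 2 gives $|T_\ell|\le CN$, and Proposition 8 gives $\eta_\ell\le CA_s(N)N^{-s}$. ∎
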